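\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\setlist{noitemsep,topsep=3pt}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{clm}[thm]{Claim}
\newenvironment{clmproof}{\begin{proof}[Proof of Claim]}{\end{proof}}
\DeclareMathOperator{\dist}{dist}
\newcommand{\N}{\mathbb N}
\newcommand{\Oh}{\mathcal O}
\newcommand{\eps}{\varepsilon}

\title{FAR-APART ERD\H{O}S--P\'OSA PROPERTY\\ OF PLANAR INDUCED MINORS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for every planar graph $H$ there are a function $f$ and an integer $d_H$ with the following property. For all positive integers $k$ and $d$, every graph contains either $k$ induced minor models of $H$ at pairwise distance more than $d$, or at most $f(k)$ balls of radius $88\max\{d,d_H\}$ that together meet all induced minor models of $H$. This settles a conjecture of Albrechtsen, Bonamy, Bourneuf, and Davies (2026), who proved the case where $H$ is a cycle. The radius is independent of $k$, and the factor in front of $d$ is independent of $H$.
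\end{abstract}

\section{Introduction}

By the theorem of Erd\H{o}s and P\'osa~\cite{EP} from 1965, a graph without $k$ disjoint cycles becomes a forest after the deletion of $\Oh(k\log k)$ vertices. Robertson and Seymour~\cite{GM5} found how far this phenomenon extends among minors: the number of vertices needed to meet all $H$ minors is bounded in terms of the number of disjoint $H$ minors exactly when $H$ is planar.

A recent line of work asks for more than disjointness in the packing, and in return covers with balls instead of vertices. Packings with no edges between their members have been studied for cycles and long cycles~\cite{AGHK}, even cycles~\cite{even}, planar minors~\cite{CRT}, and long induced cycles and long theta induced minors~\cite{CMPRR}. Packings at an arbitrary distance $d$ were obtained for cycles by Dujmovi\'c, Joret, Micek, and Morin~\cite{DJMM}, and for long cycles by Chudnovsky, Dujmovi\'c, Joret, Kaul, Micek, Morin, and Scott~\cite{long}.

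\subsection{Far-Apart Erd\H{o}s--P\'osa Property of Induced Minors}

A graph $H$ is an \emph{induced minor} of $G$ if it arises from $G$ by vertex deletions and edge contractions. In this paper, an \emph{$H$-model} in $G$ is a set $F\subseteq V(G)$ such that $H$ arises from $G[F]$ by edge contractions alone. A \emph{$d$-packing} is a collection of vertex sets at pairwise distance more than $d$, and $B_G(X,r)$ is the set of vertices within distance $r$ of $X$.

Albrechtsen, Bonamy, Bourneuf, and Davies~\cite{ABBD} deduced from their coarse Erd\H{o}s--P\'osa theorem that every graph has a $d$-packing of $k$ induced cycles of length at least $\ell$, or $\Oh(k\log k)$ balls of radius $\Oh(\max\{d,\ell\})$ meeting all such cycles. They conjectured an extension to all planar graphs.

\begin{conj}[{\cite[Conjecture 12.6]{ABBD}}]\label{conj}
For every planar graph $H$ there are a function $f_H$ and a constant $C_H$ such that, for all positive integers $k$ and $q$, every graph $G$ has either $k$ $H$-models at pairwise distance at least $q$, or a set $X$ of at most $f_H(k)$ vertices such that $G-B_G(X,C_Hq)$ has no $H$-model.
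\end{conj}

They also left open the weaker statement in which the radius may depend on $k$. For packings with no edges between their members, the problem goes back to Ahn, Gollin, Huynh, and Kwon~\cite[Conjecture 8.5]{AGHK}. Our main result proves Conjecture~\ref{conj}.

\begin{thm}\label{thm:main}
For every planar graph $H$ there are a function $f:\N\to\N$ and a positive integer $d_H$ such that, for all positive integers $k$ and $d$, every graph $G$ has either a $d$-packing of $k$ $H$-models, or a set $X$ of at most $f(k)$ vertices such that $G-B_G(X,88\max\{d,d_H\})$ has no $H$-model.
\end{thm}

Planarity is necessary, as one sees by subdividing the edges of the examples in~\cite{GM5} many times. The radius must be at least $d$ already for $H=K_3$; see~\cite{long}. We do not optimize $f$, and our proof does not give the bound $\Oh(k\log k)$ known for cycles. Nor does it give radius $1$ when $d=1$, which is conjectured in~\cite{CMPRR}.

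Theorem~\ref{thm:main} is a special case of a statement about any kind of object whose presence is forced by a planar induced minor.

\begin{thm}\label{thm:families}
For every planar graph $H$ there are a positive integer $d_H$ and a function $f:\N^2\to\N$ such that the following holds for all positive integers $c,k$ and all integers $d\ge d_H$. Let $G$ be a graph, and let $\mathcal F$ be a collection of non-empty subsets of $V(G)$, each inducing at most $c$ components. Suppose that every $H$-model in $G$ contains a member of $\mathcal F$. Then either $\mathcal F$ contains a $d$-packing of size $k$, or there is a set $X$ of at most $f(k,c)$ vertices such that $B_G(X,88d)$ meets every member of $\mathcal F$.
\end{thm}

For example, Theorem~\ref{thm:families} applies to even cycles (take $H=K_{2,3}$). It also applies to ordinary minor models of a planar graph, for which the far-apart property was conjectured by Albrechtsen and Davies (see~\cite{CRT}).

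Our starting point is the strategy of Chudnovsky et al.~\cite{long}. They cover most of the graph by parts that contain no long cycle and hence have bounded treewidth. They then consider ears, attached to a maximal packing by BFS legs. Each ear occupies a bounded number of connected pieces of those parts, so a Helly-type theorem of Alon~\cite{Alon} either packs the ears far apart or hits them all. Padding, which trades one large ball for several small ones, keeps the radius in $\Oh(d)$.

We use the same dichotomy for connections made of boundedly many pieces, and we pad by cutting paths into subpaths of length at most $d$. Three further ingredients are needed.
\begin{itemize}
\item Excluding a planar induced minor does not bound treewidth. We work instead with balanced separators made of balls (Theorem~\ref{thm:sep} below).
\item Two pieces can be far apart inside a part and yet close in $G$. We therefore need a version of Alon's theorem for the metric of $G$. We prove it by the method of Alon and Kleitman~\cite{AK}, showing that too many short connections between pieces create an $H$-model.
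\item We replace the maximal packing by a minimum hitting set $Y$, and consider connections between far-apart vertices of $Y$. Many well-spread connections yield the packing. Otherwise a few balls separate $k$ large subsets of $Y$ from each other, and the minimality of $Y$ supplies an $H$-model for each subset.
\end{itemize}

\subsection{Coarse Separators}

The proof in~\cite{GM5} rests on the grid theorem. Its coarse analogue is false~\cite{AD}, as is the weak coarse Menger conjecture~\cite{NSS}. So one cannot obtain far-apart models by first finding a large fat grid. The only structural information that we use is the following.

A graph $G$ is \emph{$(w,r)$-separable} if for every weight function $\mu:V(G)\to\mathbb R_{\ge0}$ there is a set $X$ of at most $w$ vertices such that every component of $G-B_G(X,r)$ has weight at most $\mu(V(G))/2$. Such separators were studied by Abrishami et al.~\cite{ACKPPR}.

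\begin{thm}\label{thm:sep}
For every planar graph $H$ there are positive integers $w$ and $r$ such that every graph with no $H$-model is $(w,r)$-separable.
\end{thm}

Gartland and Lokshtanov~\cite{Gartland} conjectured this with $r=1$. A version with polylogarithmically many balls of logarithmic radius, in graphs that also exclude a biclique as an induced minor, follows from~\cite{CCEL}. We know of no published proof of Theorem~\ref{thm:sep}, so we include one.

For connected $H$, our proof of Theorem~\ref{thm:main} gives $d_H=2r$ for any $r$ as in Theorem~\ref{thm:sep}. Since $r=1$ is known for cycles and long thetas (see~\cite{CMPRR}), one can take $d_H=2$ for these graphs. In particular, for induced cycles of length at least $\ell$ the radius can be made independent of $\ell$, with the number of balls depending on $\ell$ instead.

Section~\ref{sec:tools} lists the results that we quote. Section~\ref{sec:proof} contains the proofs of Theorems~\ref{thm:main}, \ref{thm:families}, and~\ref{thm:sep}.

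\section{Tools}\label{sec:tools}

We quote three theorems. The first combines the grid theorem with the existence of balanced separators in graphs of bounded treewidth.

\begin{thm}[Robertson and Seymour~\cite{GM2,GM5}]\label{thm:RS}
For every planar graph $J$ there is a positive integer $n$ such that every $J$-minor-free graph with nonnegative vertex weights has a set of at most $n$ vertices whose deletion leaves no component with more than half of the total weight.
\end{thm}

The second is the anti-isolation lemma from parameterized complexity (see~\cite{PW}). We use the following form.

\begin{thm}[{Hoppenworth, Saranurak, and Wang~\cite[Lemma 2.3]{HSW}}]\label{thm:anti}
Let $b,u_1,\dots,u_p$ be vertices of a digraph $D$, and let $\Phi_1,\dots,\Phi_p$ be sets of at most $q$ arcs each. Suppose that $D-\Phi_i$ has a directed path from $b$ to $u_j$ if and only if $i=j$. Then $p\le2^q$.
\end{thm}

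The same bound holds when $D$ is undirected and the $\Phi_i$ are sets of vertices. To see this, replace each vertex $x$ by an arc $x^-x^+$ and each edge $xy$ by arcs $x^+y^-$ and $y^+x^-$, and consider paths from $b^-$ to $u_j^+$.

\begin{thm}[Erd\H{o}s and Stone~\cite{ES}]\label{thm:ES}
Let $k\ge2$ and $t\ge1$ be integers, and let $\gamma>1-\frac1{k-1}$. If $n$ is sufficiently large, then every graph with $n$ vertices and at least $\gamma\binom n2$ edges has a complete $k$-partite subgraph with parts of size $t$.
\end{thm}

We also use the minimax theorem and the following standard inequality. Let $x_1,\dots,x_h$, $y_1,\dots,y_h$ be independent and identically distributed, and let $E$ be a binary relation. Two applications of Jensen's inequality give
\begin{equation}\label{eq:jensen}
\Pr[(x_i,y_j)\in E\text{ for all }i,j]\ \ge\ \Pr[(x_i,y_1)\in E\text{ for all }i]^h\ \ge\ \Pr[(x_1,y_1)\in E]^{h^2}.
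\end{equation}

\section{Proof of the Main Result}\label{sec:proof}

Graphs are finite and simple, $H$ has at least one vertex, and $[n]=\{1,\dots,n\}$. Balls and distances without a subscript are taken in $G$. A vertex set is \emph{connected} if it is non-empty and induces a connected subgraph. We identify paths and components with their vertex sets when convenient. Two sets \emph{touch} if their distance is at most $1$.

Let $J^{(1)}$ be the graph obtained from a graph $J$ by subdividing every edge once. Every minor of $J$ is an induced minor of $J^{(1)}$, because an unwanted edge can be removed by deleting its subdivision vertex.

Our first goal is Theorem~\ref{thm:sep}. We begin with an exchange argument. It is a coarse form of the usual proof that a minimum hitting set of a bramble is well linked~\cite{Reed}.

\begin{lem}\label{lem:exchange}
Let $n,p,r$ be positive integers. Let $G$ be a graph such that for every set $Z$ of $4n+1$ vertices there is a set $X$ of at most $n$ vertices for which every component of $G-B(X,r)$ contains at most $|Z|/(2p)$ vertices of $Z$. Then for every collection $\mathcal A$ of connected sets, either
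\begin{enumerate}[(a)]
\item $\mathcal A$ has $p+1$ pairwise non-touching members, or
\item at most $4n$ balls of radius $5r$ together meet every member of $\mathcal A$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that both outcomes fail. Let $Y$ be a smallest set such that $B(Y,r)$ meets every member of $\mathcal A$. Let $Z$ be a maximal subset of $Y$ with pairwise distances more than $4r$. Then $B(Y,r)\subseteq B(Z,5r)$, so $|Z|>4n$. Shrink $Z$ to exactly $4n+1$ vertices, and let $X$ be given by the hypothesis.

Call a component of $G-B(X,r)$ \emph{full} if it contains a member of $\mathcal A$. There are at most $p$ full components, so together they contain at most $2n$ vertices of $Z$. At most $n$ vertices of $Z$ lie in $B(X,2r)$. Hence there is a set $Z'\subseteq Z$ of size $n+1$ such that each ball $B(z,r)$ with $z\in Z'$ avoids $B(X,r)$ and lies in a component that is not full. A member of $\mathcal A$ that avoids $B(X,r)$ lies in a full component, so it avoids $B(Z',r)$ and meets $B(Y\setminus Z',r)$. Thus $(Y\setminus Z')\cup X$ contradicts the choice of $Y$.
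\end{proof}

The next lemma is a variant of the fault-tolerant subgraphs of Baswana, Choudhary, and Roditty~\cite{BCR}; see also~\cite{LMSZ}.

\begin{lem}\label{lem:preserver}
Let $a,b$ be vertices of a graph $J$, and let $q$ be a positive integer. Then $J$ has a spanning subgraph $J'$ of maximum degree at most $2^{q+1}$ such that, for every set $\Phi$ of at most $q$ vertices, if $J-\Phi$ has an $(a,b)$-path then so does $J'-\Phi$.
\end{lem}

\begin{proof}
Let $J'$ be an edge-minimal spanning subgraph with the last property. For every edge $e$ of $J'$ there is a set $\Phi_e$ of at most $q$ vertices such that $a$ and $b$ lie in distinct components of $J'-\Phi_e-e$, and $e$ joins these two components. Orient $e$ towards the component of $b$.

Let $u_1,\dots,u_p$ be the out-neighbors of a vertex $v$. If $p\ge1$ then $v\ne b$, and $J'-v-\Phi_{vu_i}$ has a $(b,u_j)$-path if and only if $i=j$. So $p\le2^q$ by Theorem~\ref{thm:anti}. By symmetry, $v$ has at most $2^q$ in-neighbors.
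\end{proof}

We now show that the coarse connectivity between a bounded number of vertices is carried by an induced subgraph whose branch vertices form small clusters. The construction adds shortest paths outside the region explored so far, as in cop decompositions~\cite{AGGNT}. It attaches them by BFS legs, as in~\cite{long}, and its BFS has delayed sources, as in~\cite{MPX}.

\begin{lem}\label{lem:skeleton}
For all positive integers $n$ and $\alpha$ there are integers $R\ge s\ge1$ such that, for every graph $G$ and every set $A$ of $\alpha$ vertices, there is a set $T$ with $A\subseteq T\subseteq V(G)$ satisfying the following.
\begin{enumerate}[(i)]
\item Every connected set of vertices of degree at least $3$ in $G[T]$ lies in a ball of radius $s$ in $G$.
\item For every set $X$ of at most $n$ vertices of $G$, any two vertices of $A$ in the same component of $G-B(X,R)$ are in the same component of $G[T\setminus B(X,s)]$.
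\end{enumerate}
\end{lem}

\begin{proof}
Let $\ell=n+1$. For $j=1,\dots,\ell$ in turn, let
\[
p_j=\alpha+21\ell\sum_{i=1}^{j-1}\Delta_i\qquad\text{and}\qquad\Delta_j=\alpha^2\,2^{np_j+1}.
\]
Let $M=10\ell\sum_{j=1}^\ell p_j\Delta_j$. Let $b_0=0$ and $b_c=2Mb_{c-1}+1$ for $c\ge1$. Finally, let
\[
\sigma=3b_{2M+1},\qquad\lambda=(M\sigma+1)^2,\qquad s=3\lambda,\qquad R=(20\ell+2)s.
\]
We may assume that every component of $G$ meets $A$.

\medskip\noindent\textbf{Legs and tracks.}
Starting with $C_0=A$, we construct sets $C_1,\dots,C_\ell$ in $\ell$ rounds. Once $C_0,\dots,C_j$ are known, let
\[
\phi_j(v)=\min_{0\le i\le j}\big((10i+5)s+\dist(v,C_i)\big),
\]
where $\dist(v,\emptyset)=\infty$. The values of $\phi_j$ at adjacent vertices differ by at most $1$.

In round $j\in[\ell]$, let $O_j=\{v:\phi_{j-1}(v)>10js\}$. Each vertex outside $O_j$ that has a neighbor with a smaller value of $\phi_{j-1}$ chooses one such neighbor as its parent. This partitions $V(G)\setminus O_j$ into rooted trees, the \emph{cells} of round $j$. Every root $v$ satisfies $v\in C_i$ and $\phi_{j-1}(v)=(10i+5)s$ for some $i<j$, which we call its \emph{level}. The roots of level $0$ are the vertices of $A$. Every cell has depth at most $(10\ell-5)s$.

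Let $J_j$ be obtained from $G$ by contracting each cell and each component of $G[O_j]$. Apply Lemma~\ref{lem:preserver} with $q=np_j$ to $J_j$ and each pair of cells rooted in $A$. The union $J_j'$ of the resulting subgraphs has maximum degree less than $\Delta_j$. For each edge of $J_j'$, choose one edge of $G$ representing it. The ends of the chosen edges and the vertices of $A$ are the \emph{portals} of round $j$. Each cell and each component of $G[O_j]$ contains at most $\Delta_j$ portals.

For each portal in a cell, the tree path from it to the root is a \emph{leg}. In each component of $G[O_j]$ that contains a portal, fix one portal $o$, and choose a shortest path in $G[O_j]$ from $o$ to every portal of the component, including $o$. These paths are the \emph{tracks} of round $j$.

We partition the vertices of each leg and track into subpaths called \emph{links}. A leg is cut by deleting each edge between a vertex and its parent $u$ for which $s$ divides $\phi_{j-1}(u)$. A track is cut into consecutive subpaths with $s$ vertices, except that the last may be shorter. Let $C_j$ be the set of first vertices of the links of the tracks of round $j$. This ends the round.

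Links from different legs or tracks are regarded as different, even if they overlap. Every link is an induced path with at most $s$ vertices, and every leg has at most $10\ell$ links. Let $\phi=\phi_\ell$. Terms with $i\ge j$ in the definition of $\phi$ exceed $10js$. Hence $O_j=\{v:\phi(v)>10js\}$, and $\phi=\phi_{j-1}$ outside $O_j$. Moreover,
\begin{equation}\label{eq:track}
10js<\phi(v)<(10j+6)s\quad\text{for every vertex $v$ on a track of round $j$.}
\end{equation}
By \eqref{eq:track} and the way legs are cut, for every $j\in[\ell]$ and every link $Q$,
\begin{equation}\label{eq:ends}
\text{$Q\subseteq O_j$ or $Q\cap O_j=\emptyset$, and no inner vertex $v$ of $Q$ has $\phi(v)=10js$.}
\end{equation}

\begin{clm}\label{clm:local}
Every ball of radius $2s$ in $G$ meets at most $p_j$ cells of round $j$ for each $j$, meets at most $M$ links of legs, and meets tracks of at most one round. Every ball of radius $s$ in $G[O_j]$ meets at most $M$ links of tracks of round $j$.
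\end{clm}

\begin{clmproof}
Let $B=B(x,2s)$. There are $\alpha$ roots of level $0$. Suppose that $B$ meets a cell of round $j$ whose root has level $i\ge1$. On this cell $\phi\ge(10i+5)s$, so both the cell and $B$ lie in $O_i$. Thus the root is within distance $10\ell s$ of $x$ in $G[O_i]$.

The component of $x$ in $G[O_i]$ contains at most $\Delta_i$ tracks of round $i$, and each is a shortest path in $G[O_i]$. On one such track, the vertices within distance $10\ell s$ of $x$ in $G[O_i]$ lie on a subpath of length at most $20\ell s$. This subpath contains the first vertices of at most $21\ell$ links of the track. So there are at most $21\ell\Delta_i$ possible roots of level $i$, and $B$ meets at most $p_j$ cells of round $j$.

The bound on links of legs now follows from the definition of $M$. Since $\phi$ varies by at most $4s$ on $B$, \eqref{eq:track} shows that $B$ meets tracks of at most one round. Finally, a ball of radius $s$ in $G[O_j]$ meets at most $\Delta_j$ tracks of round $j$, each within a subpath of length at most $2s$. So it meets at most $3\Delta_j\le M$ of their links.
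\end{clmproof}

\begin{clm}\label{clm:walk}
Let $|X|\le n$, and let $a,b\in A$ lie in the same component of $G-B(X,R)$. Then $G-B(X,2s)$ has a walk from $a$ to $b$ that is a concatenation of whole links and of edges between ends of links.
\end{clm}

\begin{clmproof}
There are $n+1$ rounds, so by Claim~\ref{clm:local} the tracks of some round $j$ all avoid $B(X,2s)$. Let $\Phi$ be the set of cells of round $j$ that meet $B(X,2s)$. Then $|\Phi|\le np_j$, and these cells lie in $B(X,R)$. So the cells of $a$ and $b$ are joined by a path in $J_j-\Phi$, and hence by a path in $J_j'-\Phi$.

Follow the edges of $G$ that represent the edges of this path. Within a cell, pass between two portals along their legs. Within a component of $G[O_j]$, pass between two portals along their tracks. This gives the required walk.
\end{clmproof}

\noindent\textbf{The set $T$.}
Two different links \emph{interact} if their sets of inner vertices touch. We show that a link $Q$ interacts with at most $2M$ links. We may assume that $Q$ has an inner vertex $x$. All links interacting with $Q$ meet $B(x,s)$. By Claim~\ref{clm:local}, at most $M$ of them come from legs, and the others come from tracks of a single round $j$. If there is one of the latter kind, then an inner vertex of $Q$ touches $O_j$, so $Q\subseteq O_j$ by \eqref{eq:ends}. All links of the latter kind then meet the ball of radius $s$ around $x$ in $G[O_j]$, so there are at most $M$ of them.

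Color the links with $1,\dots,2M+1$ so that interacting links have different colors. In increasing order of color, we choose for each link $Q$ of color $c$ a set $T_Q$ of inner vertices of $Q$ that induces at most $b_c$ components.

Let $E_Q$ be the union of the sets $T_{Q'}$ over the links $Q'$ of smaller color that interact with $Q$. Then $G[E_Q]$ has at most $2Mb_{c-1}$ components. Contract each of them in $G[Q\cup E_Q]$, and take a shortest path between the images of the two ends of $Q$. Let $T_Q$ consist of the inner vertices of $Q$ outside $E_Q$ that lie on this path. Then $T_Q$ induces at most $2Mb_{c-1}+1=b_c$ components, as required.

The \emph{special} vertices of $Q$ are its ends and the vertices of $T_Q$ with a neighbor in $E_Q$. A vertex has at most three neighbors on a shortest path. Applying this to the contracted vertices shows that $Q$ has at most $2+6Mb_{c-1}\le\sigma$ special vertices. A vertex is \emph{special} if it is a special vertex of some link.

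Let $T$ consist of all ends of links together with all the sets $T_Q$. The vertices of $A$ are portals, so $A\subseteq T$. The ends of every link $Q$ are joined in $G[T]$ by a path inside $Q\cup E_Q\subseteq B(Q,s)$. Substituting these paths into the walk of Claim~\ref{clm:walk} proves (ii).

It remains to prove (i). Let $\Gamma$ be the graph on the special vertices in which two vertices are adjacent if $G[T]$ has a path of length at most $3$ between them with no special inner vertex.

\begin{clm}\label{clm:cluster}
$\Gamma$ has no path with $\lambda$ vertices.
\end{clm}

\begin{clmproof}
The vertices of such a path lie in a ball of radius $s$ in $G$. By Claim~\ref{clm:local}, at most $M\sigma$ of them are special vertices of links of legs. Deleting these leaves a subpath with more than $M\sigma$ vertices. Its vertices are special vertices of links of tracks, all from one round $j$.

Each edge of this subpath corresponds to a path in $G[T]$ with both ends in $O_j$. If that path left $O_j$, it would have an inner vertex $v$ with $\phi(v)=10js$. By \eqref{eq:ends}, $v$ would be an end of a link and hence special, which is excluded. So the vertices of the subpath lie in a ball of radius $s$ in $G[O_j]$. By Claim~\ref{clm:local} there are at most $M\sigma$ of them, a contradiction.
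\end{clmproof}

If $u\in T_Q$ and $v\in T_{Q'}$ are adjacent and $Q\ne Q'$, then $Q$ and $Q'$ interact, so $u$ or $v$ is special. Since links are induced paths, every vertex $v$ of degree at least $3$ in $G[T]$ is therefore equal or adjacent to a special vertex $v^*$. If two such vertices $u,v$ are adjacent, then $u^*$ and $v^*$ are at distance at most $3$ in $G[T]$, so they lie in the same component of $\Gamma$. By Claim~\ref{clm:cluster}, a connected set of such vertices lies in a ball of radius $3(\lambda-2)+1\le s$. This proves (i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sep}]
Let $W$ be a planar graph with all degrees $2$ or $3$ that has $H$ as a minor, such as a large wall. Let $n$ be given by Theorem~\ref{thm:RS} for $W^{(1)}$. Let $s$ and $R$ be given by Lemma~\ref{lem:skeleton} for $n$ and $\alpha=4n+1$. Let $G$ have no $H$-model.

Consider a set $A$ of $4n+1$ vertices, and let $T$ be given by Lemma~\ref{lem:skeleton}. Obtain $G'$ from $G[T]$ by contracting each maximal connected set of vertices of degree at least $3$. Then every edge of $G'$ has an end of degree at most $2$. Consequently, every subgraph of $G'$ with minimum degree at least $2$ is induced. If the subcubic graph $W^{(1)}$ were a minor of $G'$, then $G'$ would contain a subdivision of it as a subgraph, and so as an induced subgraph. This would make $H$ an induced minor of $G$. Hence $G'$ is $W^{(1)}$-minor-free.

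Weight each vertex of $G'$ by the number of vertices of $A$ that it represents. By Theorem~\ref{thm:RS} and Lemma~\ref{lem:skeleton}(i), there is a set $X$ of at most $n$ vertices such that every component of $G[T\setminus B(X,s)]$ contains at most half of $A$. By Lemma~\ref{lem:skeleton}(ii), the same is true of every component of $G-B(X,R)$.

Thus Lemma~\ref{lem:exchange} applies to $G$ with $p=1$ and radius $R$. Given a weight function, let $\mathcal A$ consist of the connected sets with more than half of the total weight. Any two of them intersect, so at most $4n$ balls of radius $5R$ meet them all. Hence $G$ is $(4n,5R)$-separable.
\end{proof}

We shall use two consequences of separability.

\begin{lem}\label{lem:separable}
Let $G$ be $(w,r)$-separable.
\begin{enumerate}[(i)]
\item For every $\gamma\in(0,1]$ and all nonnegative vertex weights of total at most $1$, there is a set $X$ of at most $4w/\gamma$ vertices such that every component of $G-B(X,r)$ has weight at most $\gamma$.
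\item Let $p$ be a positive integer. If a collection of connected sets has no $p+1$ pairwise non-touching members, then at most $32wp$ balls of radius $5r$ together meet all its members.
\end{enumerate}
\end{lem}

\begin{proof}
Start with $X=\emptyset$ and $i=0$. Suppose that all components of $G-B(X,r)$ have weight at most $2^{-i}$. Fewer than $2^{i+1}$ of them have weight more than $2^{-i-1}$. For each of these, apply separability to the weights restricted to that component, and add the resulting centers to $X$. All components now have weight at most $2^{-i-1}$. Stopping at the least $i$ with $2^{-i}\le\gamma$ gives $|X|\le w2^{i+1}\le4w/\gamma$, proving (i).

By (i) with $\gamma=1/(2p)$, Lemma~\ref{lem:exchange} applies with $n=8wp$. This proves (ii).
\end{proof}

We turn to the replacement for Alon's theorem. For the next three lemmas, fix a connected graph $H$ with $t$ vertices, and positive integers $w,r$ such that every graph with no $H$-model is $(w,r)$-separable. Since $H$ is a minor of $K_{t,t}$, every $K_{t,t}^{(1)}$-model contains an $H$-model.

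Let $G$ be a graph and let $d\ge2r$ be an integer. A set is \emph{short} if it is the vertex set of a path of length at most $d$ in $G$. A \emph{witness} is a pair $(F,S)$ of vertex sets such that
\begin{itemize}
\item $F$ is connected and contains an $H$-model,
\item $F$ is the union of $S$ and at most $6t^2$ short sets, and
\item $F\subseteq B(S,3d)$.
\end{itemize}
We call such a set $S$ a \emph{core}. Cores are non-empty, and every $H$-model is a core.

Fix a set $U\subseteq V(G)$ that contains no core. In particular, $G[U]$ is $(w,r)$-separable. A \emph{piece} is a connected subset of $U$ or a short set; short sets need not lie in $U$. An \emph{$m$-fragment} is a non-empty union of at most $m$ pieces. A random vertex set $P$ is \emph{$\eps$-spread} if $\Pr[v\in B(P,3d)]\le\eps$ for every vertex $v$. The constants in the following lemmas may depend on $t$ and $w$, but not on $G$, $d$, or $U$.

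\begin{lem}\label{lem:spread}
For every positive integer $m$ and every $\eta\in(0,1]$ there is $\eps=\eps(m,\eta)>0$ such that, if $P$ and $P'$ are independent copies of an $\eps$-spread random $m$-fragment, then $\Pr[\dist(P,P')\le d]<\eta$.
\end{lem}

\begin{proof}
Write each $m$-fragment as a union of exactly $m$ pieces, allowing repetitions, and select one of them uniformly. The selected piece is $\eps$-spread. If two fragments are within distance $d$, then so are the selected pieces with probability at least $1/m^2$. Replacing $\eta$ by $\eta/m^2$, we may therefore assume that $m=1$.

Choose $\gamma\in(0,1]$ and then $\eps>0$ so that
\begin{equation}\label{eq:small}
8t^3\,(2\eps+\gamma+8w\eps/\gamma)<\eta^{t^2}.
\end{equation}
Suppose that the conclusion fails, and let $P_1,\dots,P_{2t}$ be independent copies of $P$. By \eqref{eq:jensen}, with probability at least $\eta^{t^2}$,
\begin{equation}\label{eq:cross}
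\dist(P_i,P_j)\le d\quad\text{whenever }i\le t<j.
\end{equation}
Whenever $\dist(P_i,P_j)\le d$, let $L_{ij}$ be a shortest path between $P_i$ and $P_j$, chosen as a function of these two sets. For distinct indices $i,j,l$, consider the following bad events.
\begin{enumerate}[(1)]
\item $P_i$ is short and $\dist(P_i,P_j)\le d$.
\item $\dist(P_i,P_j)\le d$ and $\dist(L_{ij},P_l)\le d+1$.
\item $P_i$ and $P_j$ are connected subsets of $U$ that touch.
\end{enumerate}
In (1), $P_j$ is within distance $2d$ of a vertex determined by $P_i$. In (2), $P_l$ is within distance $2d+1\le3d$ of a vertex determined by $P_i$ and $P_j$. So each of these events has probability at most $\eps$.

For (3), designate one vertex in each connected subset of $U$. Weight $v\in U$ by the probability that $P$ is a connected subset of $U$ with designated vertex $v$. Apply Lemma~\ref{lem:separable}(i) in $G[U]$ to obtain a set $X$ of at most $4w/\gamma$ vertices. If (3) occurs, then either one of the two pieces meets $B_{G[U]}(X,r)$, or their designated vertices lie in the same component of $G[U]-B_{G[U]}(X,r)$. So (3) has probability at most $8w\eps/\gamma+\gamma$.

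By \eqref{eq:small}, there is an outcome in which \eqref{eq:cross} holds and no bad event occurs. Then $P_1,\dots,P_{2t}$ are pairwise non-touching connected subsets of $U$. For $i\le t<j$, the interior of $L_{ij}$ is non-empty, is disjoint from $P_i$ and $P_j$, and touches both. It touches no other $P_l$. It also touches no other path $L_{i'j'}$, since every vertex of that path is within distance $d$ of some $P_l$ with $l\notin\{i,j\}$.

Thus the pieces and these $t^2$ paths form a $K_{t,t}^{(1)}$-model $F$. With $S=P_1\cup\dots\cup P_{2t}$, the pair $(F,S)$ is a witness and $S\subseteq U$, a contradiction.
\end{proof}

The next lemma plays the role of the weak $\eps$-net theorem in~\cite{AK}. Its use of pairs that are joined privately is in the spirit of Ding, Seymour, and Winkler~\cite{DSW}.

\begin{lem}\label{lem:net}
For every positive integer $m$ and every $\eps>0$ there is a positive integer $N=N(m,\eps)$ with the following property. For every probability measure $\nu$ on $V(G)$ there is a set $X$ of at most $N$ vertices such that $B(X,15d)$ meets every $m$-fragment $P$ with $\nu(B(P,3d))\ge\eps$.
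\end{lem}

\begin{proof}
Such a fragment contains a piece $P'$ with $\nu(B(P',3d))\ge\eps/m$. So we may assume that $m=1$, and also that $\eps\le1$. By Theorem~\ref{thm:ES}, choose $n\ge2$ such that every $n$-vertex graph with at least $\frac{\eps^2}2\binom n2$ edges contains $K_{t,t}$. Let $p=\binom n2$ and $\delta=\eps^2/(2n^2)$.

A vertex $v$ is \emph{heavy} if $\nu(B(v,6d))\ge\delta$. Let $X_1$ be a maximal set of heavy vertices at pairwise distance more than $12d$. Then $|X_1|\le1/\delta$. Let $\mathcal A$ be the collection of pieces $P$ that avoid $B(X_1,15d)$ and satisfy $\nu(B(P,3d))\ge\eps$. For $P\in\mathcal A$, no vertex of $B(P,3d)$ is heavy. If $P$ were short, then its vertices would be heavy. So all members of $\mathcal A$ are connected subsets of $U$.

For $D\subseteq U$, let $\tau(D)$ be the least number of balls of radius $3d$ in $G$ that together meet all members of $\mathcal A$ contained in $D$.

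\begin{clm}\label{clm:regions}
There are no $p$ pairwise non-touching sets $D\subseteq U$ with $\tau(D)>n$.
\end{clm}

\begin{clmproof}
Otherwise, index such sets as $D_{ab}$, where $ab$ ranges over the $2$-element subsets of $[n]$. Sample $x_1,\dots,x_n$ independently from $\nu$. For each $ab$, choose $P_{ab}\in\mathcal A$ inside $D_{ab}$ that avoids $B(x_c,3d)$ for all $c\notin\{a,b\}$. Make this choice depend only on these $n-2$ vertices $x_c$.

Let $\Gamma$ be the graph on $[n]$ in which $ab$ is an edge if $x_a,x_b\in B(P_{ab},3d)$. Since $x_a$, $x_b$, and $P_{ab}$ are independent, the expected number of edges is at least $\eps^2p$. The probability that there are $a\ne b$ with $x_a$ not heavy and $\dist(x_a,x_b)\le6d$ is at most $n^2\delta=\eps^2/2$. So there is an outcome in which this does not happen and $\Gamma$ has at least $\eps^2p/2$ edges. Let $K$ be a copy of $K_{t,t}$ in $\Gamma$. The vertices $x_a$ with $a\in V(K)$ are not heavy, so they are at pairwise distance more than $6d$.

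For each $ab\in E(K)$, let $L_{ab}$ be a shortest path in $G[P_{ab}]$ between the disjoint balls $B(x_a,3d)$ and $B(x_b,3d)$. It meets each of these balls only in one end, which is at distance exactly $3d$ from the center. Join the two ends to $x_a$ and $x_b$ respectively by shortest paths in $G$. For $a\in V(K)$, let $M_a$ be the union of the $t$ paths chosen to $x_a$, with their ends on the paths $L_{ab}$ removed.

Each $M_a$ is a connected subset of $B(x_a,3d-1)$, so the sets $M_a$ are pairwise non-touching. The paths $L_{ab}\subseteq D_{ab}$ are pairwise non-touching as well. Finally, $L_{ab}$ is disjoint from every $M_c$, and touches $M_c$ exactly when $c\in\{a,b\}$. So all these sets form a $K_{t,t}^{(1)}$-model $F$. Let $S\subseteq U$ be the union of the paths $L_{ab}$. Then $F$ is the union of $S$ and $2t^2$ paths of length $3d$, each with an end in $S$. Each of these paths is a union of three short sets. Hence $(F,S)$ is a witness, a contradiction.
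\end{clmproof}

Apply Lemma~\ref{lem:separable}(ii) in $G[U]$ to the connected sets $D$ with $\tau(D)>n$. By Claim~\ref{clm:regions}, we obtain a set $X_2$ of at most $32wp$ vertices such that every component $D$ of $G[U\setminus B(X_2,5r)]$ has $\tau(D)\le n$.

Since the members of $\mathcal A$ are connected, $\tau$ is subadditive on unions of these components. Put the components into groups one at a time, closing a group as soon as its union has $\tau>n$. Every group has $\tau\le2n$, and by Claim~\ref{clm:regions} there are at most $p$ groups. So there is a set $X_3$ of at most $2np$ vertices such that $B(X_3,3d)$ meets all members of $\mathcal A$ that avoid $B(X_2,5r)$. The lemma holds with $X=X_1\cup X_2\cup X_3$.
\end{proof}

\begin{lem}\label{lem:dichotomy}
Let $(\mathcal P_i:i\in I)$ be finitely many collections of $m$-fragments, and let $\eps,z>0$. Then either
\begin{enumerate}[(a)]
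\item there is a random pair $(i,P)$ with $P\in\mathcal P_i$ such that $P$ is $\eps$-spread and each value of $i$ has probability at most $1/z$, or
\item there is a set $X$ of at most $N(m,\eps)$ vertices such that fewer than $z$ indices $i$ have a member of $\mathcal P_i$ avoiding $B(X,15d)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Pi$ be the polytope of probability distributions on pairs $(i,P)$ with $P\in\mathcal P_i$ in which each index has probability at most $1/z$. If $\Pi$ is empty, then fewer than $z$ of the collections are non-empty, and (b) holds with $X=\emptyset$.

Suppose that $\Pi$ is non-empty and (a) fails. By the minimax theorem, there is a probability measure $\nu$ on $V(G)$ such that $\nu(B(P,3d))$ has expectation at least $\eps$ under every distribution in $\Pi$. Let $I'$ be the set of indices $i$ for which some $P_i\in\mathcal P_i$ has $\nu(B(P_i,3d))<\eps$. If $|I'|\ge z$, then the uniform distribution on the pairs $(i,P_i)$ with $i\in I'$ contradicts the choice of $\nu$. So $|I'|<z$, and Lemma~\ref{lem:net} gives (b).
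\end{proof}

We can now prove the connected case of Theorem~\ref{thm:main}, with an explicit dependence on the radius of the separators.

\begin{thm}\label{thm:technical}
Let $H$ be a connected graph, and let $w,r$ be positive integers such that every graph with no $H$-model is $(w,r)$-separable. Then there is a function $f:\N\to\N$ such that, for all integers $k\ge1$ and $d\ge2r$, every graph $G$ has either a $d$-packing of $k$ $H$-models, or at most $f(k)$ balls of radius $87d$ that together meet every $H$-model.
\end{thm}

\begin{proof}
The case $k=1$ is trivial, so let $k\ge2$. Let $t=|V(H)|$, and let
\[
m=24t^2+41,\qquad\delta=\frac1{4k},\qquad h=k(2w+1),\qquad\eta=\frac{(\delta/2)^{h^2}}{4h^4}.
\]
Let $\eps=\eps(m,\eta)$ and $N=N(m,\eps)$. Using Theorem~\ref{thm:ES}, choose $f(k)>N$ so that for every $n>f(k)$,
\begin{itemize}
\item $\binom{n-N}2\ge n^2/4$, and
\item every graph with $n-N$ vertices and at least $(1-\frac1k)\binom{n-N}2$ edges has a complete $k$-partite subgraph with parts of size $N+1$.
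\end{itemize}

Let $Y$ be a smallest set of vertices such that $B(Y,19d)$ meets every core. Then
\[
U=V(G)\setminus B(Y,19d)
\]
contains no core. Pieces and fragments below refer to this set $U$.

Let $Z$ be a maximal subset of $Y$ with pairwise distances more than $68d$. Then $B(Z,87d)$ contains $B(Y,19d)$, so it meets every $H$-model. We may therefore assume that $|Z|>f(k)$, and our task is to find the packing.

For $(y,y')\in Z^2$, let $\mathcal P_{y,y'}$ be the collection of connected $m$-fragments containing $y$ and $y'$. Apply Lemma~\ref{lem:dichotomy} to these collections with $z=\delta|Z|^2$.

\medskip\noindent\textbf{Case (a)} There is a random triple $(y,y',P)$ with $P\in\mathcal P_{y,y'}$ such that $P$ is $\eps$-spread and each pair $(y,y')$ has probability at most $1/(\delta|Z|^2)$.

Call a pair \emph{likely} if its probability is at least $1/(2|Z|^2)$. The likely pairs have total probability at least $1/2$, so there are at least $\delta|Z|^2/2$ of them.

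Sample $y_1,\dots,y_h,y_1',\dots,y_h'$ uniformly and independently from $Z$. Then, independently for each $(i,j)$ such that $(y_i,y_j')$ is likely, sample $P_{ij}$ from the distribution of $P$ conditioned on $(y,y')=(y_i,y_j')$. By \eqref{eq:jensen}, all $h^2$ sets $P_{ij}$ are defined with probability at least $(\delta/2)^{h^2}$.

By the definition of likely pairs, for every fragment $P_0$,
\[
\Pr[P_{ij}\text{ is defined and equals }P_0]\le2\Pr[P=P_0].
\]
If $i\ne i'$ and $j\ne j'$, then the experiments for $(i,j)$ and $(i',j')$ are independent. By Lemma~\ref{lem:spread}, the probability that $P_{ij}$ and $P_{i'j'}$ are both defined and within distance $d$ is then less than $4\eta$. By the choice of $\eta$, there is an outcome in which all $P_{ij}$ are defined and
\begin{equation}\label{eq:far}
\dist(P_{ij},P_{i'j'})>d\quad\text{whenever }i\ne i'\text{ and }j\ne j'.
\end{equation}
Partition $[h]$ into $k$ sets of size $2w+1$. For each part $I$, let $V_I=\bigcup_{i,j\in I}P_{ij}$. By \eqref{eq:far}, the sets $V_I$ form a $d$-packing. The following claim thus completes this case.

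\begin{clm}
Each set $V_I$ contains an $H$-model.
\end{clm}

\begin{clmproof}
It suffices to show that $G[V_I]$ is not $(w,r)$-separable. Weight each vertex $v$ by the number of $i\in I$ with $y_i=v$. The total weight is $2w+1$.

Consider a ball of radius $r$ in $G[V_I]$. By \eqref{eq:far} and $2r\le d$, any two pairs $(i,j)$ for which $P_{ij}$ meets the ball agree in a coordinate. So all these pairs lie in one row or in one column of $I\times I$. Given at most $w$ balls, delete the corresponding rows and columns. At least $w+1$ rows and at least one column remain. Since $P_{ij}$ is connected and contains $y_i$ and $y_j'$, the union of the remaining sets $P_{ij}$ is connected. It avoids the balls and has weight at least $w+1$, as required.
\end{clmproof}

\noindent\textbf{Case (b)} There is a set $X$ with $|X|\le N$ such that fewer than $\delta|Z|^2$ pairs $(y,y')$ are \emph{linked}, meaning that some member of $\mathcal P_{y,y'}$ avoids $B(X,15d)$.

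Each vertex of $X$ is within distance $34d$ of at most one vertex of $Z$. So there is a set $Z'\subseteq Z\setminus B(X,34d)$ of size $|Z|-N$. Being linked is symmetric, and $\delta|Z|^2\le\frac1k\binom{|Z'|}2$. By the choice of $f(k)$, there are disjoint sets $Z_1,\dots,Z_k\subseteq Z'$ of size $N+1$ such that no two vertices from different sets are linked.

For each $c\in[k]$, the set $(Y\setminus Z_c)\cup X$ is smaller than $Y$. So there is a witness $(F_c,S_c)$ such that $S_c$ avoids $B((Y\setminus Z_c)\cup X,19d)$. It follows that
\begin{equation}\label{eq:private}
S_c\cap B(Z_c,19d)\ne\emptyset,\qquad S_c\subseteq U\cup B(Z_c,19d),\qquad F_c\cap B(X,16d)=\emptyset.
\end{equation}

\begin{clm}\label{clm:reach}
For every $v\in F_c$ there is a connected $(12t^2+20)$-fragment that contains $v$, meets $Z_c$, and avoids $B(X,15d)$.
\end{clm}

\begin{clmproof}
A path of length at most $19d$ starting in $Z_c$ is a union of at most $19$ short sets. It avoids $B(X,15d)$, since $Z_c$ avoids $B(X,34d)$. This settles the case $v\in B(Z_c,19d)$.

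Otherwise, consider the components of $G[S_c\cap U]$ and the at most $6t^2$ short sets of the witness $(F_c,S_c)$. These are pieces contained in $F_c$, and by \eqref{eq:private} they cover $F_c\setminus B(Z_c,19d)$. Since $F_c$ is connected and meets $B(Z_c,19d)$, there is a sequence of these pieces in which the first contains $v$, consecutive ones touch, and the last touches $B(Z_c,19d)$.

A shortest such sequence has no repetitions. Distinct components of $G[S_c\cap U]$ do not touch, so it has at most $12t^2+1$ terms. Add a path of length at most $19d$ that starts in $Z_c$ and touches the last term. By \eqref{eq:private}, the union is the required fragment.
\end{clmproof}

Suppose that $c\ne c'$ and a path $L$ of length at most $d$ joins $F_c$ to $F_{c'}$. By \eqref{eq:private}, $L$ avoids $B(X,15d)$. Apply Claim~\ref{clm:reach} to both ends of $L$. The two resulting fragments and $L$ form a connected union of at most $2(12t^2+20)+1=m$ pieces. It meets $Z_c$ and $Z_{c'}$ and avoids $B(X,15d)$. So a vertex of $Z_c$ is linked to a vertex of $Z_{c'}$, a contradiction.

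Hence $F_1,\dots,F_k$ form a $d$-packing, and each of them contains an $H$-model.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:families}]
Obtain a connected planar graph $H^+$ from $H$ by adding a vertex with one neighbor in each component of $H$. Every $H^+$-model contains an $H$-model, and hence a member of $\mathcal F$. Let $w$ and $r$ be given by Theorem~\ref{thm:sep} for $H^+$, and let $d_H=2r$.

By Theorem~\ref{thm:technical} for $H^+$, we may assume that there is a set $X_0$, of size bounded in terms of $H$ and $k$, such that $G'=G-B_G(X_0,87d)$ has no $H^+$-model. Then $G'$ has no witness for $H^+$. So Lemmas~\ref{lem:spread} and~\ref{lem:dichotomy} apply to $H^+$ and $G'$ with $U=V(G')$.

Let $\mathcal F'$ consist of the members of $\mathcal F$ that avoid $B_G(X_0,88d)$. They are $c$-fragments in $G'$. Every path of length at most $d$ in $G$ between two of them lies in $G'$. Apply Lemma~\ref{lem:dichotomy} to the single collection $\mathcal F'$, with $z=1$ and $\eps=\eps(c,1/k^2)$.

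In outcome (a), Lemma~\ref{lem:spread} shows that with positive probability, $k$ independent samples form a $d$-packing in $G'$, and hence in $G$. In outcome (b), there is a set $X_1$ of at most $N(c,\eps)$ vertices such that $B_{G'}(X_1,15d)$ meets every member of $\mathcal F'$. Then $B_G(X_0\cup X_1,88d)$ meets every member of $\mathcal F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:families} to the collection of all $H$-models in $G$, with $c=|V(H)|$ and with $\max\{d,d_H\}$ in place of $d$.
\end{proof}

\end{document}
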